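# THE RATE OF CONVERGENCE OF MONOTONE SCHEMES FOR BELLMAN EQUATIONS AND FOR PRICING UNDER UNCERTAIN VOLATILITY

Claude

*Autonomous unpublished manuscript*

We determine how fast discrete models approach the superreplication price when the volatility is uncertain. More generally, we consider a uniformly parabolic Bellman equation with smooth coefficients, in any dimension. We show that every monotone scheme of mesh $h$ which is exact up to $\delta$ on cubic polynomials has uniform error $O(\delta+h^2\log(1/h))$. Thus first-order schemes converge with order one, and second-order schemes with order two up to a logarithm, although the solution need not have bounded third derivatives. One consequence is the classical rate $n^{-1/2}$ in Peng's central limit theorem. The powers are optimal, and a logarithmic factor is unavoidable.

**1. Introduction.** We study how accurately a price under model uncertainty is reproduced by a discrete model.

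Let $B$ be the process which drives an asset. In the uncertain volatility model (UVM) of Avellaneda, Levy and Parás [1] and Lyons [24], the law of $B$ is only known to lie in the set $\mathbf P$ of martingale measures with $\underline\sigma^2dt\le d\langle B\rangle_t\le\overline\sigma^2dt$. Denis and Martini [8] gave a meaning to superreplication under this nondominated family. They proved, for a large class of claims $f$, that its least cost is
$$\Lambda(f)=\sup_{P\in\mathbf P}E_Pf.$$
For $f=\varphi(B_T)$ this number is $u(0,0)$, where $u$ solves the Bellman equation
$$\partial_tu+\tfrac12\sup_{\underline\sigma\le\sigma\le\overline\sigma}\sigma^2\partial_x^2u=0,\qquad u(T,\cdot)=\varphi. \tag{1}$$
There is in general no closed formula, and already in [1] the price is computed on a trinomial tree. The convergence of such discrete prices follows from Peng's central limit theorem [26], or from the general theory of monotone schemes [3, 22]. For path-dependent claims, see [10].

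When the volatility is known, the error of an $n$-step model is of order $n^{-1/2}$, and of order $n^{-1}$ if the steps are symmetric. In terms of the space mesh $h=n^{-1/2}$, these orders are $h$ and $h^2$. The proof uses the third or fourth derivatives of $u$. For Bellman equations it breaks down: Caffarelli and Stefanelli [6] showed that $\partial_x^2u$ need not be Lipschitz, even in one dimension.

Rates which require no such smoothness go back to Krylov's method of shaking the coefficients [18]. For Lipschitz data and possibly degenerate equations, Krylov [19] obtained $h^{1/2}$ for a class of finite-difference schemes, and Barles and Jakobsen [2] obtained $h^{1/5}$ for general monotone ones. In the same setting, holding the control constant on intervals of length $\Delta$ costs at most $C\Delta^{1/6}$ [17], a bound improved to $C\Delta^{1/4}$ in [15].

Uniform ellipticity and smooth data have not so far restored the classical orders. For variable coefficients, the best finite-difference rate known to us is Krylov's $h^{2/3}$ [20]. See [11] for constant coefficients and [5] for nonconvex equations. A nearly quadratic bound is stated in [4] for a finite element method, in the stationary case with finitely many operators. It does not cover trees, Markov chains or general finite differences.

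For Peng's theorem with Lipschitz test functions, Song [27] proved the rate $n^{-\gamma/2}$, where $\gamma<1$ is a Hölder exponent of $\partial_x^2u$; see also [13]. Krylov [21] proved $n^{-1/6}$, and $n^{-1/4}$ when third moments vanish. Dolinsky [9] obtained $n^{-1/8}$ for path-dependent claims.

This paper has two goals:

- To prove that every monotone scheme for a uniformly parabolic Bellman equation converges at its order of consistency, with a logarithmic loss at order two only.
- To deduce the optimal powers of $n$ for discrete versions of the UVM and for Peng's theorem.

We start from Krylov's observation that an average of translates of a solution is a supersolution. The margin by which it is a supersolution is usually discarded, and we keep it. Suppose the averaging kernel has width $r$ and a tail as heavy as the fourth derivatives of the heat kernel. Then, at each point, the fourth derivatives of the average are bounded by $r^{-2}$ times the margin. The margin therefore absorbs the truncation error once $r$ is a large multiple of $h$. The cost is the truncated second moment of the kernel, which is $r^2\log(1/r)$.

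The opposite inequality needs a subsolution. As in [2], we obtain it from a switching system, here of the penalized kind introduced by Evans and Friedman [12]. The new feature is a fee proportional to the local margin.

Section 2 describes the equations and the schemes. Section 3 states the main result and reduces it to the existence of two barriers, which are built in Sections 4 and 5. Section 6 treats the UVM and the optimality of the rates. The classical facts that we use are stated in the Appendix.

## 2. The approximation problem.

2.1. *The Bellman equation.* Points of $\mathbb R^{1+d}$ are written $z=(t,x)$ and increments $\zeta=(\tau,y)$. We put
$$|\zeta|=(\tau^2+|y|^4)^{1/4},\qquad Q_s=\{|\zeta|<s\}.$$
This gauge satisfies the triangle inequality, and the volume of $Q_s$ is proportional to $s^{d+2}$. The symbol $\partial^k$ stands for any derivative $\partial_t^iD_x^\gamma$ with $2i+|\gamma|=k$.

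A *cubic* is a linear combination of $1,\ y_i,\ y_iy_j,\ \tau,\ y_iy_jy_k,\ \tau y_i$. For a cubic $P$, we let $\|P\|_z$ be the sum of the $|\partial^kP(z)|$ over all derivatives with $1\le k\le3$. Expanding first in time and then in space, one sees that a function differs at $z+\zeta$ from its Taylor cubic at $z$ by at most $C|\zeta|^4$ times the supremum of its derivatives $\partial^4$ on $z+Q_{|\zeta|}$.

We denote by $\mathcal W$ the space of bounded functions whose generalized derivatives $\partial_t,D,D^2$ are bounded. Let $\mathbf A$ be any nonempty set of controls, and put
$$A^\alpha=\partial_t+a^\alpha(z):D^2+b^\alpha(z)\cdot D,\qquad F[\psi]=\sup_{\alpha\in\mathbf A}(A^\alpha\psi+f^\alpha).$$
We consider the problem
$$F[u]=0\quad(t<T),\qquad u(T,\cdot)=\varphi, \tag{2}$$
under the following standing assumption.

HYPOTHESIS H. The matrices $a^\alpha$ are symmetric and $a^\alpha\ge C_0^{-1}I$. The functions $a^\alpha,b^\alpha$ and their derivatives in $(t,x)$ up to order four are bounded by $C_0$ on $\mathbb R^{1+d}$. Moreover, $\|f^\alpha\|_{\mathcal W}\le C_0$ and $|D\varphi|+|D^2\varphi|\le C_0$.

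The solution $u$ is the value function of the associated control problem, and $u-\varphi\in\mathcal W$ (Theorem A.1). Until Section 6, the positive constants $C,c$ depend only on $d,T,C_0$.

2.2. *Monotone schemes.* Set $N=2d+7$. A *scheme* consists of a set $\mathcal D\subset[0,T]\times\mathbb R^d$ and a map $v\mapsto S[v]$, where $S[v]$ is a real function on $\mathcal D\cap\{t<T\}$. The domain of $S$ is a vector space of functions on $\mathcal D$ which contains the restrictions of all continuous functions of growth $O(1+|x|^{N+2})$. For $0<h\le1/2$ and $0\le\delta\le1/2$, put
$$\chi_z(z+\zeta)=|\zeta|^2(1+|\zeta|/h)^N.$$

HYPOTHESIS S$(h,\delta)$. There is a constant $0<\nu<\infty$ such that
$$S[v](z)-S[w](z)\le\nu\sup_{z'\in\mathcal D,\ t'\ge t}\big[(v-w)(z')-(v-w)(z)\big]. \tag{3}$$
For every cubic $P$ and every real $k$,
$$\big|S[P+k\chi_z](z)-F[P](z)\big|\le\delta(1+\|P\|_z)+C_0|k|. \tag{4}$$

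Condition (3) is monotonicity. The constant $\nu$ enters none of our estimates. Condition (4) is consistency, and the term $k\chi_z$ serves to allow unbounded steps. If $S[v](z)$ involves only points within distance $h$ of $z$, it is enough to check (4) for $k=0$, after enlarging $C_0$. Indeed, at those points $0\le\chi_z\le2^N(\tau+|y|^2)$. No regularity of $S$ in $z$ is assumed.

The usual schemes have the form
$$S[v](z)=\sup_\alpha\Big\{\int\big(v(z+\zeta)-v(z)\big)\,n^\alpha(z,d\zeta)+f^\alpha(z)\Big\}, \tag{5}$$
where the $n^\alpha(z,\cdot)$ are nonnegative measures on $\{\tau\ge0\}$ of mass at most $\nu$. Hypothesis S$(h,\delta)$ then holds under two conditions. First, $\int\chi_z(z+\zeta)\,n^\alpha(z,d\zeta)\le C_0$. Second, the integrals of $\tau,\ y_i,\ y_iy_j,\ \tau y_i,\ y_iy_jy_k$ are within $\delta$ of $1,\ b^\alpha_i,\ 2a^\alpha_{ij},\ 0,\ 0$.

With a time step of order $h^2$, monotone finite differences, explicit or implicit, have $\delta=O(h^2)$ if they are centered and $\delta=O(h)$ if they are upwinded. Euler schemes with Gaussian or bounded symmetric noise have $\delta=O(h^2)$.

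2.3. *Comparison.* A *solution of the scheme* is a function $v$ such that $v-\varphi$ is bounded, $S[v]=0$ for $t<T$, and $v=\varphi$ for $t=T$. Fix such a $v$.

LEMMA 2.1. *Let $\mathcal D'\subset\mathcal D\cap\{t<T\}$, and let $U$ be continuous with $U-\varphi$ bounded. If $\sup_{\mathcal D'}S[U]<0$ and $v\le U$ off $\mathcal D'$, then $v\le U$ on $\mathcal D$. Likewise, if $\inf_{\mathcal D'}S[U]>0$ and $v\ge U$ off $\mathcal D'$, then $v\ge U$ on $\mathcal D$.*

PROOF. If $\sup(v-U)>0$, there is a maximizing sequence $z_n$ in $\mathcal D'$. By (3), $\limsup_n(-S[U](z_n))\le0$, a contradiction. The second statement is symmetric. $\square$

LEMMA 2.2. *We have $|v-\varphi|\le C(T-t)$.*

PROOF. Let $U=\varphi+C'(T-t)$ and $P(z+\zeta)=U(z)+D\varphi(x)\cdot y-C'\tau$. Then $U\le P+C\chi_z$, with equality at $z$. By (3) and (4), $S[U](z)\le C-C'+\delta C'$, which is at most $-1$ for large $C'$. Lemma 2.1 gives $v\le U$. The lower bound is proved in the same way. $\square$

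## 3. Main result.

THEOREM 3.1. *Assume* H *and* S$(h,\delta)$. *Every solution $v$ of the scheme satisfies*
$$\sup_{\mathcal D}|v-u|\le C\big(\delta+h^2\log(1/h)\big),$$
*where $C$ depends only on $d$, $T$ and $C_0$.*

COROLLARY 3.2. *Under* H, *restricting the controls to be constant on the intervals of a grid of step $\Delta=T/n\le1/4$ lowers the value by at most $C\Delta\log(1/\Delta)$.*

PROOF. The restricted value solves (5), where $\Delta\,n^\alpha(z,\cdot)$ is the law of the increment over one step of the space-time diffusion with control $\alpha$. The reward $f^\alpha(z)$ is replaced by its expected average over that step, which is $f^\alpha(z)+O(\Delta)$. Itô's formula gives S$(\sqrt\Delta,C\Delta)$ for small $\Delta$. For the other values of $\Delta$ the bound is trivial. $\square$

3.1. *Reduction to two barriers.* We use two parameters $r,\varepsilon$ with
$$0<r\le r_0,\qquad Mr^2\log(1/r)\le\varepsilon\le r. \tag{6}$$
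The constants $M\ge1$ and $r_0\le1/3$ will depend only on $d,T,C_0$. We take $r_0$ so small that $Mr\log(1/r)\le1$ for $r\le r_0$. Put
$$\eta(t)=\varepsilon+\frac{r^2}{r^2+|T-t|}+\frac{\varepsilon}{(r^2+|T-t|)^{1/2}},\qquad H(\zeta)=|\zeta|^2\Big[\Big(\frac{|\zeta|}r\Big)^{1/2}+\Big(\frac{|\zeta|}r\Big)^N\Big].$$
The integral of $\eta$ over any interval of length one is at most $C\varepsilon$.

PROPOSITION 3.3. *Under* H *and* (6), *there are continuous functions $U^\pm$ on $[0,T]\times\mathbb R^d$ with $|U^\pm-u|\le C_*\varepsilon$ and with the following property. For each sign and each $z$ with $0\le t\le T-9r^2$, there are a number $m\ge\varepsilon$ and a cubic $\Pi$ such that $\Pi(z)=U^\pm(z)$ and*
$$\|\Pi\|_z\le C_*\frac m\varepsilon,\qquad \pm(U^\pm-\Pi)(z+\zeta)\le C_*mH(\zeta),\qquad \pm F[\Pi](z)\le-\frac m{C_*}+C_*\eta(t). \tag{7}$$
*The constant $C_*$ depends only on $d,T,C_0$.*

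The number $m$ is the margin mentioned in the Introduction. It varies from point to point, and we never need an upper bound for it.

PROOF OF THEOREM 3.1. Let $K\ge1$ be a constant to be chosen, and take
$$r=K(h+\delta),\qquad\varepsilon=\max\{K\delta,\ Mr^2\log(1/r)\}.$$
If $r>r_0$, the theorem follows from Lemma 2.2. Otherwise (6) holds, and $\varepsilon\le C(\delta+h^2\log(1/h))$ once $K$ is fixed. Also $H(\zeta)\le2K^{-1/2}\chi_z(z+\zeta)$.

Let
$$U=U^++4C_*\int_t^T\eta(s)\,ds+C'\varepsilon.$$
By Lemma 2.2 we can fix $C'$ so that $v\le U$ for $t>T-9r^2$. Let $z\in\mathcal D$ with $t\le T-9r^2$. The integral above is concave on $[0,T]$. Hence $U$ lies below $P+2C_*mK^{-1/2}\chi_z$, with equality at $z$, where $P=\Pi-4C_*\eta(t)\tau+\text{const}$. By (3), (4) and (7),
$$S[U](z)\le-\frac m{C_*}-3C_*\eta+\delta\Big(1+C_*\frac m\varepsilon+4C_*\eta\Big)+2C_0C_*mK^{-1/2}.$$
We have $\delta\le1/2$ and $\delta\le\varepsilon/K\le m/K$. So, for $K$ large in terms of $C_0$ and $C_*$, the right side is at most $-C_*\eta\le-C_*\varepsilon$. Lemma 2.1 yields $v\le U\le u+C\varepsilon$. The same argument with $U^-$ and all signs reversed yields $v\ge u-C\varepsilon$. $\square$

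The scheme plays no further role in the proof.

## 4. Proof of the main result: Upper barrier.

4.1. *A kernel with a heavy tail.* Let $\langle\zeta\rangle=(r^4+|\zeta|^4)^{1/4}$ and
$$\rho(\zeta)=c_\rho\Big(\frac{r^2}{\langle\zeta\rangle^{d+4}}+\frac{\varepsilon}{\langle\zeta\rangle^{d+3}}\Big),\qquad \overline Y(z)=\int\rho(\zeta)Y(z+\zeta)\,d\zeta,$$
where $c_\rho$ makes $\int\rho=1$. Since $\varepsilon\le r$, the number $c_\rho$ lies between two positive constants depending only on $d$. For $k\le4$ we have
$$|\partial^k\rho|\le C\langle\zeta\rangle^{-k}\rho,\qquad \langle\zeta\rangle^{-d-3}\le C\rho/\varepsilon,\qquad\langle\zeta\rangle^{-d-4}\le C\rho/r^2. \tag{8}$$
For $s\ge r$, integration gives
$$\int_{Q_s}|\zeta|^2\rho\le C\big(r^2\log(2s/r)+\varepsilon s\big),\qquad\int_{Q_s^c}\rho\le C\Big(\frac{r^2}{s^2}+\frac\varepsilon s\Big). \tag{9}$$
As $\rho$ is even in $y$, (9) with $s=1$ implies
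$$|\overline Y-Y|\le C\varepsilon\|Y\|_{\mathcal W}. \tag{10}$$
Finally, for $Y\ge0$,
$$\overline Y(z+\zeta)\le(1+|\zeta|/r)^{d+4}\,\overline Y(z),\qquad\overline{\overline Y}\le C_1\overline Y. \tag{11}$$
The first inequality follows from $\langle\zeta'\rangle\le\langle\zeta'-\zeta\rangle(1+|\zeta|/r)$. The second follows from $\rho*\rho\le C_1\rho$. This holds because one of $|\zeta'|$ and $|\zeta-\zeta'|$ is at least $|\zeta|/2$, and the corresponding factor is at most $C\rho(\zeta)$.

4.2. *The linear estimate.* Let $L^\alpha=A^\alpha-\mu$, with $\mu\ge1$ large. By Theorem A.2, the bounded solution of $L^\alpha\psi=-q$ on $\mathbb R^{1+d}$ is $\psi=\Gamma^\alpha q=\int\Gamma^\alpha(\cdot,z')q(z')\,dz'$, and
$$|\partial_z^k\Gamma^\alpha(z,z')|\le C|z'-z|^{-d-k}e^{-c\sqrt\mu\,|z'-z|},\qquad0\le k\le4, \tag{12}$$
with $C,c$ independent of $\mu$.

LEMMA 4.1. *One can fix $\mu$ and $M$ so that, for every $\alpha$, every bounded $q$ and $\psi=\Gamma^\alpha q$,*
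$$|L^\alpha\overline\psi+\overline q|\le\tfrac12\overline{|q|}, \tag{13}$$
$$|\partial^k\overline\psi|\le C\,\overline{|q|}/\varepsilon\quad(k\le3),\qquad|\partial^4\overline\psi|\le C\,\overline{|q|}/r^2. \tag{14}$$

PROOF. We drop $\alpha$ and work at $z=0$. In this proof the constants do not depend on $\mu$ or $M$. For a smooth function $\phi$, put
$$\Theta[\phi]=\sum_{i,j}D_iD_j\big((a_{ij}(0)-a_{ij})\phi\big)-\sum_iD_i\big((b_i(0)-b_i)\phi\big).$$
Testing the equation $L\psi=-q$ against $\rho$ gives $L\overline\psi(0)+\overline q(0)=\int\Theta[\rho]\psi$. Also $\partial^k\overline\psi(0)=\pm\int(\partial^k\rho)\psi$. By Fubini's theorem it suffices to compare
$$\int\Theta[\rho](\zeta)\,\Gamma(\zeta,z')\,d\zeta\quad\text{and}\quad\int\partial^k\rho(\zeta)\,\Gamma(\zeta,z')\,d\zeta \tag{15}$$
with $\rho(z')$, for each fixed $z'$.

Put $s=\langle z'\rangle$ and split $\rho=\rho_1+\rho_2$. If $|z'|<r$, take $\rho_1=0$. Otherwise let $\rho_1$ be $\rho$ times a fixed smooth cutoff of $|\zeta|/|z'|$, equal to $1$ below $1/4$ and to $0$ above $1/2$. In both cases $\rho_2$ is supported in $\{\langle\zeta\rangle\ge s/5\}$, and $|\partial^k\rho_2|\le C\langle\zeta\rangle^{-k}\rho$.

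*Step* 1. *The contribution of $\rho_2$.* We claim that
$$\int_{\langle\zeta\rangle\ge s/5}\rho(\zeta)\Gamma(\zeta,z')\,d\zeta\le C\rho(z')\min(s^2,1/\mu). \tag{16}$$
On this region $|\zeta-z'|\le6\langle\zeta\rangle$, and therefore
$$\rho(\zeta)\le C\rho(z')\min\{1,(s/|\zeta-z'|)^{d+3}\}.$$
Integrating this against $|\zeta-z'|^{-d}$ gives the bound with $s^2$. The bound with $1/\mu$ follows from $\int\Gamma(\zeta,z')\,d\zeta\le C/\mu$.

Since $|\Theta[\rho_2]|\le C(1+1/s)\rho$, the contribution of $\rho_2$ to the first integral in (15) is at most $C\mu^{-1/2}\rho(z')$. Its contribution to the second is at most $Cs^{-k}\min(s^2,1)\rho(z')$. As $s\ge r\ge\varepsilon$, this is at most $C\rho(z')/\varepsilon$ for $k\le3$, and at most $C\rho(z')/r^2$ for $k=4$.

*Step* 2. *The contribution of $\rho_1$.* Here we move the derivatives onto $\Gamma$. The contribution to the second integral in (15) is at most $Cs^{-d-k}e^{-cs}$, which obeys the same two bounds by (8). This proves (14).

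The contribution to the first integral is
$$\int\rho_1\big[(a(0)-a):D^2\Gamma(\cdot,z')+(b(0)-b)\cdot D\Gamma(\cdot,z')\big].$$
By (12), on the support of $\rho_1$ the bracket differs from a linear function of $y$ by at most
$$C|\zeta|^2(1+s)^2s^{-d-3}e^{-c\sqrt\mu s}.$$
The linear function has integral zero because $\rho_1$ is even in $y$. By (9), (6) and (8), what remains is at most
$$C\big(r^2\log(2s/r)+\varepsilon s\big)(1+s)^2s^{-d-3}e^{-c\sqrt\mu s}\le C\big(M^{-1}+\mu^{-1/2}\big)\rho(z').$$
Taking $\mu$ and $M$ large gives (13). $\square$

From now on $\mu$ and $M$ are fixed.

4.3. *Extension to the whole space.* In Proposition 3.3 we may assume that $|\varphi|\le C$. Indeed, let $\varphi_1$ be a mollification of $\varphi$ at scale one. Then $u-\varphi_1$ solves (2) with data $\varphi-\varphi_1$ and $f^\alpha+A^\alpha\varphi_1$, which satisfy H with a larger constant. Given barriers for this problem, add $\varphi_1$ to $U^\pm$ and its Taylor cubic to $\Pi$. This preserves (7), because $m\ge\varepsilon\ge r^2$ implies $|\zeta|^4\le mH(\zeta)$.

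Solve (2) on $[-1,T]$. Let $\vartheta(t)\ge0$ be smooth, equal to $1$ for $t\ge0$ and to $0$ for $t\le-1$. Define
$$g^\alpha=\vartheta f^\alpha-\vartheta'u+\mu\vartheta u\quad(t<T),\qquad g^\alpha=-L^\alpha\varphi\quad(t\ge T).$$
We now write $u$ for the function equal to $\vartheta u$ for $t\le T$ and to $\varphi$ for $t>T$. It belongs to $\mathcal W(\mathbb R^{1+d})$ and is unchanged on $[0,T]\times\mathbb R^d$. The $g^\alpha$ are uniformly bounded, and they are bounded in $\mathcal W$ on $\{t<T\}$. Almost everywhere,
$$q_0^\alpha:=-(L^\alpha u+g^\alpha)\in[0,C],\qquad\inf_\alpha q^\alpha_0=0. \tag{17}$$
For $0\le t<T$ we have
$$\sup_\alpha(L^\alpha\Pi+g^\alpha)=F[\Pi]+\mu(u-\Pi).$$
When $|\Pi(z)-u(z)|\le C\varepsilon$, the last term is at most $C\eta(t)$ in absolute value at $z$. So we may verify the last inequality of (7) with $\sup_\alpha(L^\alpha\Pi+g^\alpha)$ in place of $F[\Pi]$.

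LEMMA 4.2. *Let $\psi,q$ be bounded, with $L^\alpha\psi+g^\alpha=-q$. Fix $z=(t,x)$ with $t<T$. Then $\psi=p+\Gamma^\alpha q'$, where $|\partial^kp|\le C$ for $k\le4$ and $\overline{|q'-q|}(z)\le C\eta(t)$. Moreover,*
$$L^\alpha\overline\psi(z)+g^\alpha(z)\le-\overline q(z)+\tfrac12\overline{|q|}(z)+C\eta(t). \tag{18}$$

PROOF. Let $p(z+\zeta)$ be $-\tau\,(g^\alpha(z)+Dg^\alpha(z)\cdot y)$ times a fixed smooth compactly supported function equal to $1$ on $Q_1$. Put $q'=q+g^\alpha+L^\alpha p$. Then
$$|q'-q|(z+\zeta)\le C\min(|\zeta|^2,1)+C\,\mathbf 1_{\{t+\tau\ge T\}},$$
and (9) gives the bound on $\overline{|q'-q|}(z)$. We have $L^\alpha p(z)=-g^\alpha(z)$. Applying (10) to the derivatives of $p$ gives $|L^\alpha\overline p-L^\alpha p|\le C\varepsilon$. Now (18) follows from (13) for $\psi-p$. $\square$

PROOF OF PROPOSITION 3.3 (Upper barrier). Take $U^+=\overline u$, which is within $C\varepsilon$ of $u$ by (10). Let $\Pi$ be its Taylor cubic at $z$, and let
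$$m=\inf_\alpha\overline{q^\alpha_0}(z)+\eta(t).$$
Since $q_0^\alpha\ge0$, (18) gives $L^\alpha\Pi(z)+g^\alpha(z)\le-m/2+C\eta(t)$ for every $\alpha$.

Choose $\alpha$ with $\overline{q_0^\alpha}(z)\le m$, and write $u=p+\Gamma^\alpha q'$ as in Lemma 4.2. Then $\overline{|q'|}(z)\le Cm$. By (14) and (11),
$$\|\Pi\|_z\le Cm/\varepsilon,\qquad|\partial^4\overline u(z+\zeta)|\le Cmr^{-2}(1+|\zeta|/r)^{d+4}.$$
As $N\ge d+6$, Taylor's formula gives $|\overline u-\Pi|(z+\zeta)\le CmH(\zeta)$. $\square$

## 5. Proof of the main result: Lower barrier.

5.1. *A switching system with a variable fee.* By (8) there is $C_2\ge1$ such that
$$L^\alpha\overline Y\le C_2r^{-2}\,\overline Y\qquad\text{for all bounded }Y\ge0. \tag{19}$$
Put
$$\theta=\frac{r^2}{8C_2},\qquad\kappa=\frac1{6C_1},\qquad R^\alpha=(1-\theta L^\alpha)^{-1}.$$
The operator $R^\alpha$ is positive, and $R^\alpha1=(1+\mu\theta)^{-1}<1$. By Theorem A.2, all the $R^\alpha$ are dominated by one translation-invariant operator $\hat R$, with kernel
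$$C\theta^{-1}\tau^{-d/2}\exp(-\tau/\theta-c|y|^2/\tau)\,\mathbf 1_{\{\tau>0\}}.$$
The kernel of $\hat R^j$ is a constant times $(\tau/\theta)^{j-1}$ times this one. Hence
$$\text{the kernel of }\hat R^{d+1}\text{ is at most }Cr^{-d-2}e^{-c|\zeta|/r}\le C\rho(\zeta). \tag{20}$$

LEMMA 5.1. *There are bounded continuous functions $V,e$ on $\mathbb R^{1+d}$ such that, with*
$$\psi^\alpha=R^\alpha(V+\theta g^\alpha),\qquad W=\sup_\alpha\psi^\alpha,\qquad G^\alpha=W-\psi^\alpha,$$
*we have*
$$V=W-e,\qquad e=\min\Big\{1,\ \kappa\inf_\alpha\overline{G^\alpha}\Big\}. \tag{21}$$
*Moreover, $W\le u$.*

One may think of $\psi^\alpha$ as the value of holding the control $\alpha$ for an exponential time of mean $\theta$, then paying the fee $e$ and choosing again.

PROOF. Let $\mathcal E$ be the set of functions $e$ such that $0\le e\le1$ and
$$e(z+\zeta)\le(1+|\zeta|/r)^{d+4}e(z)\quad\text{for all }z,\zeta. \tag{22}$$
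This set is convex, and it is compact for locally uniform convergence.

For $e\in\mathcal E$, the map $V\mapsto\sup_\alpha R^\alpha(V+\theta g^\alpha)-e$ is an increasing contraction of $C_b(\mathbb R^{1+d})$. Here the supremum is continuous by Theorem A.3. Let $V_e$ be its fixed point. By (17), $R^\alpha(u+\theta g^\alpha)\le u$. Hence $V_e\le u$, and the associated $W$ satisfies $W\le u$.

By (11), the second formula of (21), computed from $V_e$, defines a map from $\mathcal E$ into itself. We check that it is continuous. Iterating the fixed point equations gives, for every $j$,
$$|V_e-V_{e'}|\le\sum_{i<j}\hat R^i|e-e'|+(1+\mu\theta)^{-j}\|V_e-V_{e'}\|_\infty.$$
The functions $V_e$ are bounded uniformly in $e\in\mathcal E$. So $e_n\to e$ implies $V_{e_n}\to V_e$ boundedly and pointwise. The corresponding functions $G^\alpha$ differ by at most $2\hat R|V_{e_n}-V_e|$, uniformly in $\alpha$. The images of the $e_n$ therefore converge pointwise, hence in $\mathcal E$. The Schauder–Tychonoff theorem gives a fixed point. $\square$

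The definition of $\psi^\alpha$ can be written
$$L^\alpha\psi^\alpha+g^\alpha=-q^\alpha,\qquad q^\alpha=\frac{V-\psi^\alpha}\theta=\frac{G^\alpha-e}\theta. \tag{23}$$
By (21) and (11), $\overline e\le\overline{G^\alpha}/6$ for every $\alpha$. Therefore
$$\overline{q^\alpha}-\tfrac12\overline{|q^\alpha|}\ge\frac{\overline{G^\alpha}}{4\theta},\qquad\overline{|q^\alpha|}\le\frac{2\overline{G^\alpha}}\theta. \tag{24}$$

5.2. *The distance to the solution.* We show that, in spite of the fee, the average of $W$ is nearly a supersolution.

LEMMA 5.2. *We have $0\le u-W\le C\varepsilon$, and $\overline{G^\alpha}\le C\varepsilon$ for every $\alpha$.*

PROOF. Put $w=u-W\ge0$.

*Step* 1. For every $\alpha$ we have $\overline W=\overline{\psi^\alpha}+\overline{G^\alpha}$. For $t<T$, (18), (24) and (19) give
$$L^\alpha\overline W+g^\alpha\le-\frac{\overline{G^\alpha}}{4\theta}+\frac{\overline{G^\alpha}}{8\theta}+C\eta\le C\eta.$$
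For $t>T$ we apply (13) to $\psi^\alpha-\varphi$. Its source differs from $q^\alpha$ by a bounded function supported in $\{t\le T\}$. Using (9), we obtain in the same way $L^\alpha(\overline W-\overline\varphi)\le C\eta$.

The function $I(t)=C\int_t^\infty e^{-\mu(s-t)}\eta(s)\,ds$ satisfies $L^\alpha I=-C\eta$ and is $O(\varepsilon)$. The maximum principle (Theorem A.4) on $\{t>T\}$ gives $\overline\varphi\le\overline W+I$ there. By (10), $u\le\overline W+C\varepsilon$ for $t\ge T$. A second application, on $\{t<T\}$ and with (17), extends this inequality to the whole space. By (10) again,
$$\overline w\le C\varepsilon.$$

*Step* 2. The function $Y=u-\psi^\alpha=w+G^\alpha$ is nonnegative and solves $L^\alpha Y=-(q_0^\alpha-q^\alpha)$. By (13), (17), (24) and (19),
$$\frac{\overline{G^\alpha}}{4\theta}-C\le L^\alpha\overline Y\le\frac{\overline w+\overline{G^\alpha}}{8\theta}.$$
Hence $\overline{G^\alpha}\le\overline w+C\theta\le C\varepsilon$. In particular $e\le C\varepsilon$.

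*Step* 3. We have $w\le Y=R^\alpha(w+e+\theta q_0^\alpha)\le\hat Rw+C\varepsilon$. Iterating $d+1$ times and using (20), we get $w\le C\overline w+C\varepsilon\le C\varepsilon$. $\square$

We decrease $r_0$ so that this lemma gives $e<1$. Then $e=\kappa\inf_\alpha\overline{G^\alpha}$ everywhere.

5.3. *Regularity of the functions $\psi^\beta$.* Fix $z$ with $0\le t\le T-9r^2$, and use $\zeta$ as a coordinate centered at $z$. Choose $\alpha$ with $\overline{G^\alpha}(z)\le e(z)/\kappa+\theta\eta(t)$, and put $m=\overline{G^\alpha}(z)/\theta+\eta(t)$. Then
$$m\ge\varepsilon\ge r^2,\qquad\kappa\big(m-2\eta(t)\big)\le e(z)/\theta\le\kappa m. \tag{25}$$
Although $m$ is defined from one control, it bounds the Taylor remainders for all of them.

LEMMA 5.3. *For every $\beta\in\mathbf A$ there is a cubic $\Pi_\beta$, with all coefficients bounded by $Cm/\varepsilon$, such that*
$$|\psi^\beta-\Pi_\beta|\le CmH,\qquad L^\beta\Pi_\beta(z)+g^\beta(z)=-q^\beta(z).$$

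PROOF. Let $\omega=(1+|\zeta|/r)^N$, and define
$$\|Y\|_{(1)}=r^{-d-2}\int|Y|/\omega,\qquad\|Y\|_{(\infty)}=\sup|Y|/\omega.$$
Since $\omega$ is submultiplicative, $\hat R$ is bounded for both norms, and (20) gives
$$\|\hat R^{d+1}Y\|_{(\infty)}\le C\|Y\|_{(1)}. \tag{26}$$
Call a function *small* if it is bounded in absolute value by $Cmr^2(1+|\zeta|/r)^{d+4}$. Because $N=2d+7$, both norms of a small function are at most $Cmr^2$. The fee $e$ is small by (22) and (25).

*Step* 1. *The function $V$ is close to a cubic in the mean.* By Lemma 4.2 and (24), $\psi^\alpha=p+\Gamma^\alpha q'$ with $\overline{|q'|}(z)\le Cm$. For $|\zeta'|>r$, let $P_{\zeta'}$ be the Taylor cubic of $\Gamma^\alpha(\cdot,\zeta')$ at the origin. For $|\zeta'|\le r$, let $P_{\zeta'}=0$. For $s\ge r$ we have
$$\frac1{|Q_s|}\int_{Q_s}|\Gamma^\alpha(\zeta,\zeta')-P_{\zeta'}(\zeta)|\,d\zeta\le Cs^4\langle\zeta'\rangle^{-d-4}.$$
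If $|\zeta'|\ge2s$, this is Taylor's formula with (12). If $|\zeta'|<2s$, the mean of $\Gamma^\alpha$ is at most $Cs^{-d}$. When $P_{\zeta'}\ne0$, its mean is at most $C\sum_{k\le3}s^k|\zeta'|^{-d-k}$. Both are bounded as claimed.

Let $P$ be the sum of $\int P_{\zeta'}\,q'(\zeta')\,d\zeta'$ and the Taylor cubic of $p$. By (12) and (8), all coefficients of $P$ are bounded by $Cm/\varepsilon$. By the last display and (8), the mean of $|\psi^\alpha-P|$ on $Q_s$ is at most $Cms^4/r^2$.

On $Q_s$ we have $\rho\ge cr^2s^{-d-4}$. So the mean of $|V-\psi^\alpha|=\theta|q^\alpha|$ there is at most $Cms^2$. Summing over dyadic $s\ge r$ gives
$$\|V-P\|_{(1)}\le Cmr^2. \tag{27}$$

*Step* 2. *A pointwise bound.* Let $\ell_\beta(y)$ be the first-order Taylor polynomial in $y$ of $L^\beta P+g^\beta$ at the origin. Its coefficients are at most $Cm/\varepsilon$. Put $Z^\beta=\psi^\beta-P-\theta\ell_\beta$. Then
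$$Z^\beta=R^\beta(V-P+\Phi^\beta),\qquad\Phi^\beta=\theta(L^\beta P+g^\beta-\ell_\beta)+\theta^2L^\beta\ell_\beta. \tag{28}$$
We have
$$|L^\beta P+g^\beta-\ell_\beta|\le C\frac m\varepsilon\big(|\zeta|^2+|\zeta|^3\big)+C\,\mathbf 1_{\{\tau\ge T-t\}}.$$
The indicator is at most $|\zeta|^2/(T-t)\le Cm|\zeta|^2/r^2$. Also $|L^\beta\ell_\beta|\le C(m/\varepsilon)(1+|\zeta|)$. Since $\varepsilon\ge r^2$, the functions $\Phi^\beta$ are small, uniformly in $\beta$.

The function $\ell=\sup_\beta\ell_\beta$ is convex in $y$ and does not depend on $\tau$. From $V+e-P=\sup_\beta(\theta\ell_\beta+Z^\beta)$ and (28) we get
$$|V-P-\theta\ell|\le\hat R|V-P|+\text{a small function}. \tag{29}$$
With (27), this gives $\|\theta\ell\|_{(1)}\le Cmr^2$. The absolute value of a convex function at the center of a ball is at most $C$ times the mean of its absolute value on that ball. Hence $\|\theta\ell\|_{(\infty)}\le Cmr^2$.

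Now (29) reads $|V-P|\le\hat R|V-P|+Cmr^2\omega$. We iterate this $d+1$ times and use (26) and (27). Returning to (28), we conclude that
$$\|V-P\|_{(\infty)}+\|\theta\ell\|_{(\infty)}+\sup_\beta\|Z^\beta\|_{(\infty)}\le Cmr^2. \tag{30}$$

*Step* 3. *A Hölder bound.* Call $Y$ *regular* if
$$|Y(\zeta)-Y(\zeta')|\le Cmr^2(|\zeta-\zeta'|/r)^{1/2}\quad\text{on }Q_{2r}.$$
By (28), (30) and Theorem A.3 at scale $r$, the $Z^\beta$ are regular, uniformly in $\beta$. So are the $\Phi^\beta$. Indeed, $Q_{3r}$ lies before time $T$, and there $L^\beta P+g^\beta-\ell_\beta$ has $\mathcal W$-norm at most $Cm/r^2$ and vanishes at the origin together with its spatial gradient. The term $\theta^2L^\beta\ell_\beta$ is Lipschitz there with constant $Cmr^2$. The fee $e$ is regular by (22) and (25).

On $Q_{2r}$, the supremum defining $W$ may be restricted to those $\beta$ for which $\psi^\beta>W-mr^2$ somewhere in $Q_{2r}$. For such $\beta$, (30) shows that $\theta\ell_\beta\ge-Cmr^2$ at some point with $|y|\le2r$. It also shows that $\theta\ell_\beta\le\theta\ell\le Cmr^2$ for $|y|\le3r$. So the affine function $\theta\ell_\beta$ has slope at most $Cmr$.

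It follows that $W-P=\sup_\beta(\theta\ell_\beta+Z^\beta)$ is regular. Hence $V-P+\Phi^\beta$ is regular for every $\beta\in\mathbf A$.

*Step* 4. *Conclusion.* We apply the Schauder estimate of Theorem A.3 to (28). It shows that $Z^\beta$ has a Taylor polynomial $P_\beta$ of parabolic degree two at the origin, with $|\partial^kP_\beta(0)|\le Cmr^{2-k}$ and
$$|Z^\beta-P_\beta|\le Cm|\zeta|^2(|\zeta|/r)^{1/2}\quad\text{on }Q_r.$$
Outside $Q_r$, (30) gives $|Z^\beta-P_\beta|\le CmH$. Take $\Pi_\beta=P+\theta\ell_\beta+P_\beta$. It has the same derivatives up to order two at $z$ as $\psi^\beta$, and (23) holds classically near $z$. This proves the lemma. $\square$

PROOF OF PROPOSITION 3.3 (Lower barrier). Take $U^-=W$, which is within $C\varepsilon$ of $u$ by Lemma 5.2. Choose $\beta_n$ with $G^{\beta_n}(z)\to0$. Along a subsequence, the cubics $\Pi_{\beta_n}$ converge to a cubic $\Pi$ with $\Pi(z)=W(z)$ and $\|\Pi\|_z\le Cm/\varepsilon$. From $W\ge\psi^{\beta_n}$ we get $W\ge\Pi-CmH$. Finally, (23) and (25) give
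$$\sup_\beta(L^\beta\Pi+g^\beta)(z)\ge e(z)/\theta\ge\kappa m-2\kappa\eta(t).$$
This proves (7), and completes the proof of Theorem 3.1. $\square$

## 6. Application to the UVM and to Peng's central limit theorem.

6.1. *Rates.* Take $T=1$. Let $\mathbf M$ be a nonempty set of centered laws on $\mathbb R^d$ whose covariance matrices are at least $\lambda I$, with $\lambda>0$. Let $\Sigma$ be the closed convex hull of these matrices. We let $\mathbf P$ be the set of continuous martingale laws with $B_0=0$ and $d\langle B\rangle_t/dt\in\Sigma$, and we put $\Lambda(f)=\sup_{P\in\mathbf P}E_Pf$. This is the superreplication price [8, 25], and also Peng's $G$-expectation [7].

Let $\Lambda_n(f)$ be the corresponding supremum over processes $(B_{k/n})_{k\le n}$ started at $0$ such that, given the past, the law of $\sqrt n(B_{(k+1)/n}-B_{k/n})$ lies in $\mathbf M$. It is computed by backward recursion. Peng's theorem asserts that $\Lambda_n(\varphi(B_1))\to\Lambda(\varphi(B_1))$.

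For $d=1$, the trinomial tree for (1) corresponds to the symmetric laws on $\{0,\pm\overline\sigma\}$ of variance at least $\underline\sigma^2$. If $\mathbf M$ consists of all centered laws on $\{\underline\sigma\le|\xi|\le\overline\sigma\}$, then $\Lambda_n$ is the superreplication price in discrete time.

THEOREM 6.1. *Suppose that the sixth moments of the laws in $\mathbf M$ are bounded. Let $\varphi$ satisfy $|D\varphi|+|D^2\varphi|\le1$. Let $f=\Psi(B_{t_1},\dots,B_{t_l})$, where the $t_i$ are multiples of $1/n$ and $|\Psi(x)-\Psi(x')|\le\max_i|x_i-x'_i|$. Then, for $n\ge2$,*
$$|\Lambda_n(\varphi(B_1))-\Lambda(\varphi(B_1))|\le\frac C{\sqrt n},\qquad|\Lambda_n(f)-\Lambda(f)|\le Cl\,\frac{\log n}{\sqrt n}.$$
*If all third moments vanish and the absolute moments of order $2d+9$ are bounded, then*
$$|\Lambda_n(\varphi(B_1))-\Lambda(\varphi(B_1))|\le C\,\frac{\log n}n,\qquad|\Lambda_n(f)-\Lambda(f)|\le\frac{Cl}{\sqrt n}.$$
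*The constant $C$ depends only on $d$, $\lambda$ and the moment bound.*

PROOF. *Step* 1. We begin with $\varphi(B_1)$, and we may assume that $n$ is large. The continuous price solves (2) with $\mathbf A=\mathbf M$, with $2a^\alpha$ the covariance of $\alpha$, and with $b^\alpha=f^\alpha=0$. The discrete price solves (5), where $n^\alpha$ is $n$ times the law of $(1/n,\xi/\sqrt n)$ and $\xi$ has law $\alpha$.

In the second case of the theorem, S$(n^{-1/2},0)$ holds, and Theorem 3.1 applies directly.

In the first case, replace $\xi$ by $\xi\mathbf 1_{\{|\xi|\le n^{1/5}\}}$. The recursion preserves Lipschitz constants. So this changes the price by at most
$$\sqrt n\,\sup_{\mathbf M}E|\xi|\mathbf 1_{\{|\xi|>n^{1/5}\}}\le Cn^{-1/2}.$$
The truncated scheme satisfies S$(n^{-3/10},Cn^{-1/2})$, and Theorem 3.1 bounds its error by $Cn^{-1/2}$.

Write $e_n$ for the rate obtained in this step, namely $n^{-1/2}$ or $n^{-1}\log(1+n)$.

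*Step* 2. Let $\mathcal T\psi(x)=\sup_{\mathbf M}E\psi(x+\xi)$, and let $\mathcal G_t$ be the semigroup of the continuous problem. Let $\psi$ be $1$-Lipschitz, and put $E_n=\|\mathcal T^n\psi-\mathcal G_n\psi\|_\infty$. Then $E_1\le C$.

For $n\ge2$, put $j=\lfloor n/2\rfloor$ and $k=n-j$. By Theorem A.5, the function $k^{-1/2}(\mathcal G_j\psi)(\sqrt k\,\cdot)$ has first and second derivatives bounded by $C$. Since $\mathcal T$ does not increase uniform distances, Step 1 gives
$$E_n\le E_j+\|\mathcal T^k\mathcal G_j\psi-\mathcal G_k\mathcal G_j\psi\|_\infty\le E_j+C\sqrt k\,e_k.$$
Thus $E_n\le C\log n$ in the first case and $E_n\le C$ in the second. After rescaling by $\sqrt n$, this is the required bound for one date.

For $l$ dates we apply it on each interval $[t_{i-1},t_i]$, going backward, with the earlier coordinates frozen. Each intermediate payoff is again $1$-Lipschitz, and the errors add. $\square$

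6.2. *Optimality.* The powers of $n$ cannot be improved, even when $\mathbf M$ is a single law of variance one on $\mathbb R$:

- If its third moment is nonzero, the payoff $\sin B_1$ has error of exact order $n^{-1/2}$.
- For steps $\pm1$, the payoff $\cos B_1$ has error $\cos(n^{-1/2})^n-e^{-1/2}\sim-e^{-1/2}/(12n)$.
- For the same steps, the Lipschitz payoff $\operatorname{dist}(B_1,n^{-1/2}\mathbb Z)$ has error of exact order $n^{-1/2}$.

Under uncertainty, the logarithms in Theorems 3.1 and 6.1 cannot be dropped either.

PROPOSITION 6.2. *Let $d=1$ and $p\in\{3,4\}$. There is a set $\mathbf M$ of two compactly supported centered laws of variance one, symmetric if $p=4$, with the following property. For some functions $\varphi_n$, whose derivatives up to order $p-2$ are uniformly bounded, and for all large $n$,*
$$\Lambda_n(\varphi_n(B_1))-\Lambda(\varphi_n(B_1))\ge c\,n^{1-p/2}\sqrt{\log n}.$$

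PROOF. Choose laws $\pi_\pm$ whose moments of order less than $p$ are those of the standard Gaussian, and whose $p$th moments differ from the Gaussian one by $\pm1$. Two-point laws do this for $p=3$, and symmetric three-point laws for $p=4$. Then $\mathbf P$ consists of Wiener measure alone.

Let $J$ be the largest integer with $27^J\le n^{1/4}$. Let $\varphi_n$ be the $2\pi$-periodic function of mean zero whose derivative of order $p-2$ is the classical Riesz product
$$\operatorname{Im}\prod_{j=1}^J\big(1+iJ^{-1/2}\cos3^jx\big).$$
This function has mean zero and is bounded by $\sqrt e$. Its Fourier coefficient at each $3^j$ is $J^{-1/2}/2$. Bernstein's inequality gives $|\varphi_n^{(p+1)}|\le Cn^{1/4}$.

Let $u_k$ be the solution of the backward heat equation with terminal value $\varphi_n$, taken at time $k/n$. Construct a chain $X_k$ by using at step $k$ the law $\pi_\pm$ with the sign of $u_{k+1}^{(p)}(X_k)$. Taylor's formula gives
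$$E\varphi_n(X_n)-u_0(0)=\frac{n^{1-p/2}}{p!}\Big(\frac1n\sum_{k<n}E\big|u^{(p)}_{k+1}(X_k)\big|+O(n^{-1/4})\Big).$$
The function $|u_{k+1}^{(p)}|$ has Lipschitz constant at most $Cn^{1/4}$. By Theorem 6.1, we may replace $X_k$ by a Gaussian variable of variance $k/n$ at a cost $o(1)$, uniformly in $k$.

Let $1\le j\le J$, and consider the indices $k$ with $1-(k+1)/n\in(9^{-j-1},9^{-j}]$. There are at least $cn9^{-j}$ of them. For each, the Gaussian variable has density at least $c$ modulo $2\pi$. The Fourier coefficient at $3^j$ then shows that the Gaussian expectation is at least $cJ^{-1/2}9^j$. Summing over $j$, we find that the bracket is at least $c\sqrt J-o(1)$. $\square$

**7. Conclusion.** For uniformly parabolic Bellman equations, the lack of higher derivatives costs at most a logarithm in the error of a monotone scheme. In particular, the trinomial tree computes the UVM price of a smooth claim within $O(n^{-1}\log n)$, and Peng's theorem holds for smooth test functions with the classical rate $n^{-1/2}$.

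Several questions are not settled here. The correct power of the logarithm lies between $1/2$ and $1$, and the moment assumptions of Theorem 6.1 are probably not minimal. The proof uses uniform ellipticity and takes place in the whole space. It therefore does not cover a vanishing lower volatility, barriers, or claims which depend on the whole path.

## APPENDIX

We state the classical results used above. Hypothesis H is in force. Since the coefficients are equicontinuous, $F$ is unchanged when $\mathbf A$ is replaced by a suitable countable subset.

THEOREM A.1 ([16], Chapter 4). *Let $u$ be the supremum, over adapted controls, of $E[\varphi(X_T)+\int_t^Tf^{\alpha_s}(s,X_s)\,ds]$, where $X$ starts from $x$ at time $t$ and has drift $b^{\alpha_s}$ and diffusion matrix $2a^{\alpha_s}$. Then $\|u-\varphi\|_{\mathcal W}\le C$ on $[-1,T]\times\mathbb R^d$, and $F[u]=0$ almost everywhere.*

THEOREM A.2 ([14], Chapter 9). *For large $\mu$ and bounded $q$, the equation $L^\alpha\psi=-q$ has a unique bounded solution on $\mathbb R^{1+d}$. It is given by the kernel $\Gamma^\alpha=e^{-\mu\tau}p^\alpha$, where $p^\alpha$ is the transition density of the diffusion with constant control $\alpha$. With $z'-z=(\tau,y)$ and $k\le4$,*
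$$|\partial_z^k\Gamma^\alpha(z,z')|\le C\tau^{-(d+k)/2}\exp(-\mu\tau/2-c|y|^2/\tau)\,\mathbf 1_{\{\tau>0\}},$$
*with $C,c$ independent of $\mu$. The operator $(1-\theta L^\alpha)^{-1}$ has kernel $\theta^{-1}e^{-\tau/\theta}\Gamma^\alpha$, also on functions of polynomial growth.*

The bounds in [14] concern spatial derivatives of $p^\alpha$ on a bounded time interval. Time derivatives are obtained from the equation. For $\tau>1$, the Chapman–Kolmogorov identity introduces a factor $e^{C\tau}$, which is absorbed by $\mu$. Inequality (12) follows, since $\mu\tau+|y|^2/\tau\ge c\sqrt\mu\,|\zeta|-1$.

THEOREM A.3 ([23], Chapters IV and VII). *Let $\mathcal L$ be a uniformly parabolic linear operator with bounded Lipschitz coefficients on $Q_3$. Let $Z$ be a strong solution of $\mathcal LZ=Y$ with $|Z|+|Y|\le1$. Then $\|Z\|_{C^{1/2}(Q_2)}\le C$. If also $\|Y\|_{C^{1/2}(Q_2)}\le1$, then $\|Z\|_{C^{2+1/2}(Q_1)}\le C$. Here the Hölder norms are the parabolic ones.*

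THEOREM A.4 ([23], Chapter VII). *Let $-\infty\le t_0<t_1\le\infty$. Let $Y\in\mathcal W$ on $\{t_0<t<t_1\}$ satisfy $\sup_\alpha L^\alpha Y\ge0$ almost everywhere. If $t_1<\infty$, assume that $Y\le0$ at time $t_1$. Then $Y\le0$.*

This is the maximum principle for strong solutions. It extends from bounded cylinders to these domains because $\mu>0$ and $Y$ is bounded.

THEOREM A.5 (Evans–Krylov; [23], Chapter XIV, and [26], Appendix C). *Let $\Sigma$ be a compact convex set of positive definite matrices, and let $\mathcal G_t$ be the semigroup of $\partial_tw=\frac12\sup_{a\in\Sigma}a:D^2w$. If $\psi$ is $1$-Lipschitz, then $\mathcal G_t\psi$ is $1$-Lipschitz and $|D^2\mathcal G_t\psi|\le Ct^{-1/2}$. The constant depends only on $d$ and on the extreme eigenvalues of the matrices in $\Sigma$.*
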